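\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
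\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}

\begin{document}

\title{Wild initial data for the Euler equations up to the Lipschitz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth solution of the three-dimensional periodic Euler equations on $[0,T]$ can be approximated, in $W^{1,p}$ for any $p<\infty$ and uniformly on $[0,T]$, by a continuum of weak solutions with one common initial datum. These solutions conserve energy and belong to $C^\beta$ for all $\beta<1$. Hence, locally in time, wild initial data are dense in the whole range $\beta<1$, and they approximate smooth data in the $C^\beta$ norm. Density was known for $\beta<1/3$ in the $L^2$ norm, and it fails for $\beta=1$.
\end{abstract}

\maketitle

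\section{Introduction}

We study uniqueness for the incompressible Euler equations on the three-dimensional torus,
\begin{equation}\label{eq:E}
\partial_tv+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0,\qquad v(\cdot,0)=v_0 .
\end{equation}
A weak solution $v\in C([0,T];L^2_w(\T))$ is \emph{admissible} if $\|v(t)\|_{L^2}\le\|v_0\|_{L^2}$ for all $t$. A Lipschitz solution is the only admissible solution with its initial datum \cite{Lions,BDS}. Daneri, Runa and Sz\'ekelyhidi \cite{DRS} ask for the regularity threshold at which admissibility stops implying uniqueness, and they use the following notion.

\begin{definition}
A divergence-free field $v_0$ is \emph{wild in $C^\beta$ on $[0,T]$} if \eqref{eq:E} has infinitely many admissible solutions in $L^\infty(0,T;C^\beta(\T))$.
\end{definition}

They prove that wild data are dense in $L^2$ when $\beta<1/3$. We show that, as long as a classical solution exists, the threshold for density is $\beta=1$.

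\begin{theorem}\label{thm:main}
Let $\bar u$ be a smooth solution of the Euler equations on $\T\times[0,T]$, and let $p<\infty$ and $\varepsilon>0$. There are a divergence-free field $v_0$ and a continuum of distinct weak solutions $v$ of \eqref{eq:E} on $[0,T]$, all with datum $v_0$, such that
\begin{enumerate}
\item[(i)] $\sup_t\|v(t)-\bar u(t)\|_{W^{1,p}}\le\varepsilon$;
\item[(ii)] $v\in L^\infty(0,T;W^{1,q})$ for every $q<\infty$, and for $|x-y|\le1/2$
\[
|v(x,t)-v(y,t)|\le C|x-y|\,\bigl|\log|x-y|\bigr|^{125};
\]
\item[(iii)] $v$ satisfies the local energy equality, and in particular conserves energy.
\end{enumerate}
\end{theorem}

Local existence for smooth data and the Sobolev embedding give the following consequence.

\begin{corollary}\label{cor:main}
Let $0<\beta<1$. The data which are wild in $C^\beta$ on some interval $[0,T]$, $T>0$, are dense among the divergence-free fields of $L^2(\T)$. Their closure in $C^\beta$ contains every smooth divergence-free field.
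\end{corollary}

The range of exponents is optimal, by weak-strong uniqueness. Density cannot be improved to genericity either. Let $X_T$ be the $L^2$-closure of the data of smooth solutions on $[0,T]$. Our wild data lie in $X_T$ and are dense there. On the other hand, any admissible solution obeys $\|v(t)-\bar u(t)\|_{L^2}\le C_{\bar u}\|v_0-\bar u(0)\|_{L^2}$ for each smooth solution $\bar u$. So there is at most one admissible solution when $v_0$ lies in the dense $G_\delta$ set $\bigcap_j\bigcup_{\bar u}\{\|v_0-\bar u(0)\|_{L^2}<(jC_{\bar u})^{-1}\}$. This argument goes back to Lions; see \cite{Lions,Gal}.

In one respect Theorem \ref{thm:main} gives less than \cite{DRS}. There $T$ is arbitrary, whereas we stay within the lifespan of the smooth solution being approximated, and that lifespan can be finite \cite{OAI,ABC}. For $\beta>1/3$ and arbitrary fixed $T$, density would require energy-conserving solutions past the blow-up time for a dense set of data. We do not settle this.

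Wild data were first constructed for bounded solutions in \cite{DS10}, and their density was proved in \cite{SzW}. The H\"older results \cite{Dan,DanSz,DRS} rest on convex integration, the last one on the scheme of \cite{Ise,BDSV}. They prescribe the energy, which is impossible above $1/3$ \cite{CET}. Mengual \cite{Men} and Cheskidov, Zeng and Zhang \cite{CZZ} obtain non-uniqueness of admissible solutions from special data in $C^\beta$ with $\beta$ close to $1$, but their solutions are not shown to keep this regularity. Vishik \cite{Vis} proved non-uniqueness with vorticity in $L^p$ for the forced planar equations. The force was recently removed by Choi \cite{Choi}, Coiculescu \cite{Coi} and Hou, Qin, Song and Zhang \cite{HQSZ,HQSZ2}; the solutions of \cite{Choi} belong to $C^\beta(\R^2)$ for every $\beta<1$. These theorems concern specially designed two-dimensional flows. We know of no earlier density result in three dimensions for any $\beta\ge1/3$.

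We now describe the proof, which does not use convex integration. Its overall plan is that of \cite{Choi,HQSZ}; see also \cite{CP} for an inverse cascade in the Navier--Stokes equations. We insert into the flow $N$ small, well separated blobs of vorticity, each much smaller and faster than the one before. A fixed point argument tunes them so that their instabilities are not excited. A tiny change of the datum then excites the last blob, whose far field excites the previous one, and so on up to the first. Two obstacles appear in three dimensions, and they lead to a different kind of blob.
\begin{itemize}
\item In the plane, transport of vorticity controls a blob after its instability has saturated. Here nothing does, so the instability must switch itself off. Our blob is a thin shear layer of strength $A$ carrying a short wave. The surrounding strain amplifies the wave by a factor $\exp(cA^{1/6})$, and then tilts it until the growth stops. We must also show that the tilted wave leaves a signal in the far field.
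\item The layer lives for about $A$ turnover times in a flow with no symmetry, and the available stability estimate loses a factor $e^{CA}$. We therefore solve the equations up to an error smaller than $e^{-A^2}$, and follow the dependence on the surrounding flow with a sharp weight.
\end{itemize}
The equations for short waves are those of \cite{CC,FV,LH}; for nonlinear expansions see \cite{CGM}. Beating a crude energy estimate with a very accurate approximation is Grenier's method \cite{Gre}. Amplification of one localized oscillation by another also drives the blow-up construction of \cite{OAI}. We use no theorem from these works.

Section \ref{s:prel} collects two elementary tools. In Section \ref{s:main} we state two propositions and deduce Theorem \ref{thm:main} from them. The first is proved in Section \ref{s:prep}. Section \ref{s:guide} fixes the parameters for the second. Sections \ref{s:ode} and \ref{s:blob} treat one blob, Section \ref{s:array} assembles the blobs, and Section \ref{s:chain} follows the signal through them.

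\section{Preliminary results}\label{s:prel}

\subsection{Notation}
We write $(\nabla u)_{ij}=\partial_ju_i$, $(a\otimes b)_{ij}=a_ib_j$ and $\dv(w\otimes m)_j=\partial_i(w_im_j)$. A dot denotes a time derivative. The Biot--Savart operator $\curl(-\Delta)^{-1}$ is denoted by $\cK$ on $\R^3$ and by $\cK_{\mathbb T}$ on $\T$. We use the classical local theory \cite{KP}: the Euler equations are well posed, with continuous dependence, in $W^{s,q}$ for $s>1+3/q$, and these norms grow at most like $\exp(C\int\|\nabla u\|_{L^\infty}dt)$.

\subsection{Iteration with loss of derivatives}

\begin{lemma}\label{l:iter}
Let $|\cdot|_r$, $0\le r\le r_0$, be norms which are non-decreasing in $r$, and let $\vartheta\le1/2$. Suppose that $|\cT0|_{r_0}\le K$, and that $|\cT x-\cT x'|_{r-L}\le\vartheta|x-x'|_r$ whenever $L\le r\le r_0$ and $|x|_r,|x'|_r\le2K$. Then $x_j=\cT^j0$ satisfies, as long as $jL\le r_0$,
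\[
|x_{j+1}-x_j|_{r_0-jL}\le K\vartheta^j,\qquad |x_{j+1}-\cT0|_{r_0-jL}\le2K\vartheta .
\]
\end{lemma}

\begin{proof}
Use induction on $j$. The first bound for the previous indices keeps the iterates in the ball of radius $2K$, and summing it gives the second.
\end{proof}

\subsection{Vorticity in an external field}\label{ss:metric}
Let $\tilde H$ be a divergence-free field on $\R^3\times[0,T]$ whose spatial derivatives of every positive order are bounded, and let $\Phi$ be its flow. Consider the vorticity equation with velocity $\tilde H+\cK\omega$. Put
\[
\cG=\nabla\Phi^T\nabla\Phi,\qquad\cB=\cG^{-1},\qquad m=\nabla\Phi^T(\cK\omega)\circ\Phi .
\]
Then $\omega\circ\Phi=\nabla\Phi\curl m$, and the equation becomes
\begin{equation}\label{eq:metric}
\partial_tm+\curl m\times w+\nabla p=0,\qquad w=\cB m,\qquad\dv w=0 .
\end{equation}
With $\nabla\cB(m,m)_j=m\cdot(\partial_j\cB)m$ we have
\begin{equation}\label{eq:id}
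\curl m\times w=w\cdot\nabla m+\tfrac12\nabla\cB(m,m)-\tfrac12\nabla(m\cdot w).
\end{equation}
We denote by $\Pi_\cG f$ the $L^2$ field which differs from $f$ by a gradient and satisfies $\dv\cB\,\Pi_\cG f=0$. The usual energy estimates, applied to $\cK\omega$, give local existence for \eqref{eq:metric}, with Sobolev norms growing at most like $\exp(C\int(1+\|w\|_{W^{1,\infty}})dt)$.

\begin{lemma}\label{l:stab}
Let $m'$ solve \eqref{eq:metric} for the metric $\cG'$, and let $m$ solve it for $\cG$ with a right-hand side $f$ in the first equation. If $1+\|w\|_{W^{1,\infty}}+\|w'\|_{W^{1,\infty}}\le L$, then
\[
\|(m'-m)(t)\|_{L^2}\le Ce^{CLt}\Bigl(\|(m'-m)(0)\|_{L^2}+\sup_{[0,t]}\bigl(\|f\|_{L^2}+\|\cB'-\cB\|_{L^\infty}\|m\|_{L^2}\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $z=\Pi_{\cG'}(m'-m)$. Both $m'-m-z$ and $w'-w-\cB'z$ are bounded in $L^2$ by $C\|\cB'-\cB\|_{L^\infty}\|m\|_{L^2}$. Test the equation
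\[
\partial_tz+\curl z\times w'+\curl m\times(w'-w)+\nabla q=-f
\]
with the divergence-free field $\cB'z$. Integration by parts bounds the contribution of the second term by $CL\|z\|_{L^2}^2$, and Gr\"onwall's inequality applies.
\end{proof}

\section{Prepared flows and proofs of the main results}\label{s:main}

Given a Lipschitz path of matrices $M(t)$, we always write
\[
\dot F=MF,\qquad F(0)=\Id,\qquad G=F^TF,\qquad B=G^{-1}.
\]

\begin{definition}\label{d:prep}
The path $M$ is \emph{non-degenerate} if $M(0)$ is symmetric and, in some right-handed orthonormal basis and for some $c>0$,
\begin{equation}\label{eq:nd}
M_{12}(0)=0,\qquad M_{13}(0)>0,\qquad G_{12}(t)\le-ct^2\quad\text{on }[0,T].
\end{equation}
A smooth solution $\bar u$ is \emph{prepared} if $\bar u(\cdot,0)$ is affine near a point $\bar x(0)$, and $\bar M(t)=\nabla\bar u(\bar x(t),t)$ is non-degenerate along the trajectory $\bar x(t)$ of that point.
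\end{definition}

Since $G_{12}(0)=0$ and $\dot G_{12}(0)=2M_{12}(0)$, condition \eqref{eq:nd} is stable under $W^{1,\infty}$-small changes of $M$ which keep $M(0)$ symmetric with $M_{12}(0)=0$. A prepared solution is irrotational near $\bar x(t)$ for all $t$.

\begin{proposition}\label{p:prep}
For any $p<\infty$, every smooth solution on $[0,T]$ is a limit of prepared solutions in $C([0,T];W^{1,p})$.
\end{proposition}

For a prepared solution we use the basis of \eqref{eq:nd}. We also fix a smooth divergence-free field $\varpi$ with zero mean, equal to $(e_1\otimes e_3+e_3\otimes e_1)(x-\bar x(0))$ near $\bar x(0)$.

\begin{proposition}\label{p:chain}
Let $\bar u$ be prepared, $p<\infty$ and $\varepsilon>0$. There are $c>0$, smooth divergence-free fields $u_N$ and positive numbers $\theta_N\to0$ with the following properties. For $0\le\theta\le\theta_N$ the solution $v_{N,\theta}$ with datum $u_N+\theta\varpi$ is smooth on $[0,T]$. It satisfies (i) and (ii) of Theorem \ref{thm:main}, with bounds independent of $N$ and $\theta$. Moreover
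\[
\sup_t\|v_{N,\theta_N}(t)-v_{N,0}(t)\|_{L^2}\ge c .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{p:prep} we may assume that $\bar u$ is prepared. By (ii) and the equation, the $v_{N,\theta}$ form a precompact set in $C(\T\times[0,T])$. Pass to a subsequence along which $v_{N,0}\to v^0$. Given $s\in[0,c]$, continuous dependence provides $\theta\in[0,\theta_N]$ with $\sup_t\|v_{N,\theta}-v_{N,0}\|_{L^2}=s$. Along a further subsequence these solutions converge uniformly to a weak solution $v^s$ with $\sup_t\|v^s-v^0\|_{L^2}=s$. Thus the $v^s$ are distinct, and they have the same datum because $\theta_N\to0$. Properties (i) and (ii) pass to the limit. So does the local energy equality, since the pressures converge in $L^2$.
\end{proof}

\section{From smooth to prepared flows}\label{s:prep}

We modify the deformation along one trajectory by adding short waves.

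\begin{lemma}\label{l:wave}
Let $u$ be a smooth solution on $[0,T]$, and let $M(t)$ be its gradient along the trajectory of $x_0$. Let $n$ be a unit vector orthogonal to $\curl u(x_0,0)$, and let $m\perp n$. Define $y(t)\perp n$ by $y(0)=0$ and $G\dot y-m\in\R n$. Then there are smooth solutions converging to $u$ in $C([0,T];W^{1,p})$, whose initial gradient at $x_0$ is $M(0)+m\otimes n$, and whose deformation gradients at $x_0$ converge to $F(\Id+y\otimes n)$ in $C^2([0,T])$.
\end{lemma}

\begin{proof}
Let $\varphi$ be transported by $u$, with $\varphi(\cdot,0)=n\cdot(x-x_0)$ on a small ball around $x_0$. Let $\chi$ be a cut-off supported in this ball and equal to $1$ near $x_0$. Put $\xi=\nabla\varphi$ and solve
\[
(\partial_t+u\cdot\nabla)a=-\nabla u\,a+\pi\xi,\qquad\pi=2|\xi|^{-2}\,\xi\cdot\nabla u\,a,\qquad a(\cdot,0)=\chi m .
\]
Then $a\cdot\xi=0$. Define
\[
u_{\rm app}=u+\lambda^{-2}\curl\bigl(|\xi|^{-2}\xi\times a\,\cos\lambda\varphi\bigr)=u+\lambda^{-1}a\sin\lambda\varphi+O(\lambda^{-2}).
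\]
Since $(u_{\rm app}-u)\cdot\xi=O(\lambda^{-2})$, this field solves the equations up to $O(\lambda^{-2})$, with pressure correction $\lambda^{-2}\pi\cos\lambda\varphi$. Let $u^\lambda$ be the exact solution with the same datum, and let $z=u^\lambda-u_{\rm app}$. The pressure gradient in the equation for $z$ is a singular integral of the residual and of $z\cdot\nabla(u^\lambda+u_{\rm app})$. So, while $|\nabla z|\le1$, we have $\|z\|_{L^{100}}\lesssim\lambda^{-2}$ and $\|z\|_{W^{3,100}}\lesssim\lambda^2$. Interpolation gives
\[
\|z\|_{L^\infty}\lesssim\lambda^{-3/2},\qquad\|\nabla z\|_{C^{1/20}}\lesssim\lambda^{-1/2}.
\]
Hence $u^\lambda$ exists on $[0,T]$ for large $\lambda$. From $-\Delta p^\lambda=\tr(\nabla u^\lambda)^2$ and Schauder estimates,
\[
\nabla u^\lambda=\nabla u+a\otimes\xi\cos\lambda\varphi+o(1),\qquad\nabla^2p^\lambda=\nabla^2p-\pi\,\xi\otimes\xi\cos\lambda\varphi+o(1)
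\]
uniformly. Along the $u^\lambda$-trajectory of $x_0$ we have $\lambda\varphi\to0$, because $(u^\lambda-u)\cdot\xi=O(\lambda^{-3/2})$. As $\dot M^\lambda=-(M^\lambda)^2-\nabla^2p^\lambda$, the gradient $M^\lambda$ along this trajectory converges to $M+a\otimes\xi$ in $C^1([0,T])$.

On the limiting trajectory $\xi=F^{-T}n$ is orthogonal to both $a$ and $\curl u$. Therefore $\frac d{dt}F^Ta=-F^T(\curl u\times a)+\pi n\in\R n$, and $a=F\dot y$. It follows that $F(\Id+y\otimes n)$ is the deformation gradient of $M+a\otimes\xi$. Finally, $\limsup_\lambda\sup_t\|u^\lambda-u\|_{W^{1,p}}$ tends to zero with the radius of the ball.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:prep}]\hfill

\subsection*{Step 1 - Three waves}
Fix $x_0$. Applying Lemma \ref{l:wave} with $n\times m=-\curl u(x_0,0)$, we may assume that $M(0)$ is symmetric. For large $K$ we apply the lemma twice more, with $(m,n)=(Ke_1,e_2)$ and then with $(m,n)=(Ke_2,e_1)$. The second application is allowed, because the vorticity at $x_0$ is then parallel to $e_3$. The new initial gradient is the symmetric matrix $M_K=M(0)+K(e_1\otimes e_2+e_2\otimes e_1)$. The new deformation gradient is as close as we wish in $C^2$ to
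\[
F_2=F_1(\Id+z\otimes e_1),\qquad F_1=F(\Id+Ky\otimes e_2).
\]
Here $y\perp e_2$ with $G\dot y-e_1\in\R e_2$, and $z\perp e_1$ with $F_1^TF_1\dot z-Ke_2\in\R e_1$.

\subsection*{Step 2 - Non-degeneracy}
We verify \eqref{eq:nd} for $F_2$. Put $s=Kt$; the constants in this step do not depend on $K$. We have $y=te_1+O(t^2)$ and $\dot y_1=\dot y\cdot G\dot y\gtrsim1$, so $y_1\approx|y|\approx t$. The Gram matrix of $F_1e_2,F_1e_3$ thus has determinant $\approx1+s^2$, off-diagonal entry $O(t(1+s))$, and last entry $\approx1$. Hence $\dot z_2\approx K/(1+s^2)$ and $\dot z_3=O(1)$. In particular $z$ is bounded, and $z_2\approx1$ for $s\ge1$.

Let $a=(1,0,1)/\sqrt2$. Let $a'=(1,0,-1)/\sqrt2+O(1/K)$ be a unit vector orthogonal to $a$ and to $M_Ka$. For any bounded vector $b$ we have $F_2b=K(b_2+z_2b_1)Fy+O(1)$. So for $s\ge1$
\[
F_2a\cdot F_2a'\ge cs^2-Cs,
\]
which is positive for $s\ge s_0$, say. On $[0,s_0]$, as $K\to\infty$, we have $F\to\Id$, $Ky\to se_1$ and $z\to(\arctan s)e_2$, in $C^2$ with respect to $s$. Hence $F_2a\cdot F_2a'$ converges in $C^2([0,s_0])$ to
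\[
\tfrac12\bigl((1+s\arctan s)^2+(\arctan s)^2-1\bigr)\gtrsim s^2 .
\]
Its value and first derivative at $s=0$ vanish exactly, by the choice of $a'$. So it is $\gtrsim t^2$ on $[0,T]$ for large $K$. Since $M_Ka$ is not parallel to $a$, condition \eqref{eq:nd} holds in the basis $(a,-a',\pm a\times a')$ for a suitable sign. Reversing all three vectors if necessary makes the basis right-handed.

\subsection*{Step 3 - Making the datum affine}
Take a vector potential, vanishing to third order at $x_0$, for the difference between the datum and its first order Taylor polynomial. Cut it off at radius $\rho$ and subtract its curl from the datum. The result is affine near $x_0$ and has the same gradient there. The change is $O(\rho^{3/q})$ in $W^{2,q}$. For $q>3$ continuous dependence shows that $\nabla u$ and $\nabla^2p$ converge uniformly on $\T\times[0,T]$ as $\rho\to0$. Thus $M$ converges in $C^1$, and \eqref{eq:nd} persists.
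\end{proof}

\section{Guide to the subsequent sections}\label{s:guide}

From now on $\bar u$ is prepared. We fix a small $\kappa>0$, depending only on $\bar u$ and $T$. Let $\cM$ be the convex set of symmetric trace-free paths $M$ with $M_{12}(0)=0$ and $\|M-\bar M\|_{W^{1,\infty}}\le\kappa$. Condition \eqref{eq:nd} holds uniformly on $\cM$. For large $A_0$ we set
\[
A_{n+1}=A_n^4,\qquad h_n=\exp(-A_n^{1/2000}),\qquad d_n=h_{n+2},\qquad\ell_n=h_{n+3},\qquad\tau_n=\kappa A_n^{-1/4}.
\]
The $n$-th blob is a layer with shear $A_n$, diameter about $\ell_n$ and thickness about $h_n\ell_n$. It lies at distance about $d_n$ from the next blob. During $[0,\tau_n]$ it amplifies a wave by a factor $\Lambda_n$ with $\log\Lambda_n\approx A_n^{1/6}$. For every fixed $C$,
\begin{equation}\label{eq:scales}
A_{n+1}^C\ll h_n^{-1},\qquad h_{n+1}\ll h_n^C,\qquad h_{n+4}^{-C}\ll\Lambda_n,\qquad h_{n+5}\ll\Lambda_n^{-C}.
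\end{equation}
The last two relations hold because $4^4/2000<1/6<4^5/2000$.

Constants, including the exponent in $A^C$, may depend on $\bar u$, $T$, $\varpi$ and $\kappa$. They never depend on $A_0$, $n$ or $N$. The symbol $o(1)$ refers to $A_0\to\infty$ and is uniform in $n$ and $N$. In Sections \ref{s:ode} and \ref{s:blob} we drop the index $n$. A prime marks an object belonging to a second path $M'$ or a second external field, and $\delta f=f'-f$.

\section{Amplification step}\label{s:ode}

Let $M\in\cM$. In this section the metric $G(t)$ is constant in space. For $f\in\R^3$ let $\cE f$ be the vector with the same first two components as $f$ and with $(B\cE f)_3=0$. Put $V=B\cE e_1$. Then $m=Ay_3\cE e_1$, $w=Ay_3V$ is a shear flow solving \eqref{eq:metric}. With
\[
\gamma_j=G_{1j}/G_{11},\qquad\hat G_{ij}=G_{ij}-G_{1i}G_{1j}/G_{11}\qquad(i,j\in\{2,3\}),
\]
one has $V=(1/G_{11}+\gamma_2^2/\hat G_{22},\,-\gamma_2/\hat G_{22},\,0)$. The shear transports the phase $\xi(t)\cdot y$, where
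\[
\xi=e_2-Ye_3,\qquad Y(t)=A\int_0^tV_2\,ds .
\]
By \eqref{eq:nd} we have $-\gamma_2\approx t^2$, $|\dot\gamma_2|\lesssim t$, $\dot Y\approx At^2$ and $Y\approx At^3$ on $[0,T]$. The amplitude $k(t)\in\R^3$ of a wave with this phase will solve
\begin{equation}\label{eq:L}
\dot k+\cL k=0,\qquad\cL k=A(V\cdot k)e_3+Ae_2\times\cQ_0k,\qquad\cQ_0k=B\Bigl(k-\frac{\xi\cdot Bk}{\xi\cdot B\xi}\,\xi\Bigr).
\end{equation}
Let $\cU(t,s)$ be the propagator of \eqref{eq:L}. Write $w=\cQ_0k$ and $m=Gw$, and define $\eta$ and $p$ by
\[
k_1=-A\eta,\qquad k_3+Yk_2=p-A(\gamma_3+Y\gamma_2)\eta .
\]
We have $w_2=Yw_3$, $m_1=k_1$ and $m_3+Ym_2=k_3+Yk_2$. Expanding $m=Gw$ gives $p=Dw_3$, where $D=\hat G_{22}Y^2+2\hat G_{23}Y+\hat G_{33}\approx1+Y^2$, and
\begin{equation}\label{eq:wm}
w_1=-A\eta/G_{11}-(\gamma_3+Y\gamma_2)w_3,\qquad m_2=-A\gamma_2\eta+(\hat G_{22}Y+\hat G_{23})w_3 .
\end{equation}
Equation \eqref{eq:L} says that $\dot k_1=-Aw_3$, $\dot k_2=0$ and $\frac d{dt}(k_3+Yk_2)=A(w_1-V_1k_1)$. Thus $w_3=\dot\eta$, and substitution of \eqref{eq:wm} yields
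\begin{equation}\label{eq:ode}
D\dot\eta=p,\qquad\dot p=q\eta,\qquad q=A(\dot\gamma_3+Y\dot\gamma_2).
\end{equation}

Put $\varrho(t)=\sqrt A(1+At^3)$. Let $k_\pm$ be the solutions with $k_2=0$ and $\eta_\pm(0)=1$ such that $p_+(0)=\sqrt A$ and $p_-(\tau)=-\varrho(\tau)\eta_-(\tau)$. Define
\[
W(t)=\eta_+(\min\{t,\tau\}),\qquad\Lambda=W(\tau).
\]

\begin{lemma}[Growth]\label{l:growth}
On $[0,\tau]$,
\[
\pm\frac{p_\pm}{\eta_\pm}\approx\varrho,\qquad\frac{\dot W}W\approx\frac{\sqrt A}{1+At^3},\qquad\eta_-\approx\frac1{(1+At^3)W}.
\]
In particular $\log\Lambda\approx A^{1/6}$, and on $[0,\tau]$ we have $W\gtrsim\exp(c(\sqrt At)^{2/3})$. For $0\le s\le t\le T$,
\[
|\cU(t,s)|+|\cU(s,t)|\le A^CW(t)/W(s),\qquad|k_\pm(t)|\le A^CW(t)^{\pm1}.
\]
\end{lemma}

\begin{proof}
Since $\dot\gamma_3=2M_{13}(0)+O(t)$ and $Y|\dot\gamma_2|\lesssim At^4$, we have $q\approx A$ on $[0,\tau]$ if $\kappa$ is small. There $\varrho^2/D\approx A$ and $0\le\dot\varrho\le3\kappa^2A$. The ratios $\varrho_\pm=\pm p_\pm/\eta_\pm$ solve $\pm\dot\varrho_\pm=q-\varrho_\pm^2/D$. Therefore $c\varrho$ and $C\varrho$ are barriers, forward in time for $\varrho_+$ and backward for $\varrho_-$. This gives the first two relations. The third follows because the Wronskian $\eta_+\eta_-(\varrho_++\varrho_-)$ is constant. Expressing the propagator through these two solutions proves its bound on $[0,\tau]$.

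For $t\ge\tau$ we have $|q|/D\lesssim t^{-2}$ and $|\dot D|/D\lesssim t^{-1}$. So the system for $(\eta,t\dot\eta)$ has coefficients $O(1/t)$, and its propagator on $[\tau,T]$ is bounded by $(T/\tau)^C$.
\end{proof}

A small change of the strain turns part of the decaying wave into the growing one.

\begin{lemma}[Input]\label{l:in}
Let $M,M'\in\cM$, put $\mu(t)=\sup_{[0,t]}|\delta M|$, and assume $\mu(\tau)\le h$. Then $W'\approx W$ and $\cU'(t,0)k_-(0)=\fc\,k_+'+(1-\fc)k_-'$, where, for some $c_*\approx1$,
\begin{equation}\label{eq:c}
\fc=c_*\sqrt A\int_0^\tau\eta_-\eta_-'\Bigl[2\,\delta M_{13}+O\bigl(t(1+At^2)^2\mu\bigr)\Bigr]dt .
\end{equation}
\end{lemma}

\begin{proof}
Since $|\delta\cL|\le A^C\mu$, Duhamel's formula gives $|\delta k_+|\le A^ChW$ on $[0,\tau]$, so $W'\approx W$. At $t=0$ the relation between $k$ and $(\eta,p)$ does not depend on $M$. Hence $\fc=\delta\varrho_-(0)/(\sqrt A+\varrho_-'(0))$. The quantity $\eta_-p_-'-\eta_-'p_-$ vanishes at $\tau$, and integrating its derivative we find
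\[
\delta\varrho_-(0)=\int_0^\tau\eta_-\eta_-'\Bigl(\delta q+\frac{\varrho_-\varrho_-'}{DD'}\,\delta D\Bigr)dt .
\]
Now $|\delta G|\lesssim t\mu$, $\delta\dot G=2\delta M+O(t\mu)$ and $|\delta Y|\lesssim At^2\mu$. Therefore $\delta q=A(2\delta M_{13}+O((t+At^3)\mu))$ and $|\delta D|\lesssim(1+Y)^2t\mu+(Y+t)At^2\mu$. Since $\varrho_-\varrho_-'/(DD')\approx A(1+Y)^{-2}$, formula \eqref{eq:c} follows.
\end{proof}

The growing wave changes the total stress of the layer, both directly and through the momentum it transports across the layer. With $w_+=\cQ_0k_+$ and $m_+=Gw_+$, the relevant quantity will be
\begin{equation}\label{eq:Sigma}
\Sigma=w_+\otimes m_++A\bigl(V\otimes\cE\Theta+B\cE\Theta\otimes\cE e_1\bigr),\qquad\Theta(t)=\int_0^t\dot\eta_+m_+\,ds .
\end{equation}
Clearly $|\Sigma|\le A^CW^2$ on $[0,T]$.

\begin{lemma}[Output]\label{l:out}
For $t\le A^{-1/16}$,
\[
\Sigma(t)=-A^{3/2}\Lambda^2\bigl[g(t)(e_1\otimes e_2+e_2\otimes e_1)+O(A^{-1/16})\bigr],
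\]
where $|g|\lesssim1$, and $g(t)\gtrsim1$ for $t\ge\tau$.
\end{lemma}

\begin{proof}
We drop the index $+$. Let $t_0=A^{-0.27}$. Lemma \ref{l:growth} gives $\eta\le\Lambda\exp(-cA^{0.04})$ on $[0,t_0]$, so this interval can be ignored in all the estimates below. It also gives
\begin{equation}\label{eq:before}
\eta+t|\dot\eta|\lesssim\Lambda(t/\tau)^{20}\ \text{ on }[t_0,\tau],\qquad\eta\approx\Lambda\ \text{ on }[\tau/2,\tau].
\end{equation}
Since $m-k\in\R\xi$, equation \eqref{eq:L} becomes $\dot m+A\dot\eta\,\cE e_1=\dot m_2\,\xi$. Differentiating the identity $\xi\cdot Bm=0$ we obtain $(\xi\cdot B\xi)\,\dot m_2=2\dot Y\dot\eta+B\xi\cdot\dot Gw$. For $t\ge t_0$ the tilt $Y$ is large, and $B\xi=-Y(e_3+O(t+1/Y))$. By \eqref{eq:wm},
\begin{equation}\label{eq:m2}
\dot m_2=\frac{A\eta}Y\bigl(2M_{13}(0)+O(t+1/Y)\bigr)+O\Bigl(\bigl(1+\frac1{tY}\bigr)|\dot\eta|\Bigr).
\end{equation}

For $t\ge\tau$ put $z=Y\eta$ and $\Xi=|m_2|+|z|/t$. By \eqref{eq:wm} we have $m_2=\hat G_{22}\dot z+\hat G_{23}\dot\eta$ and $Y|\dot\eta|\lesssim\Xi$. Together with \eqref{eq:m2} this gives
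\[
|\dot z|\lesssim|m_2|+\Xi/Y,\qquad|\dot m_2|\lesssim(AtY^{-2}+Y^{-1})\,\Xi .
\]
The last coefficient has bounded integral over $t\ge\tau$, and $1/Y=o(1)$. Gr\"onwall's inequality, applied to $\sup_{[\tau,t]}\Xi$, yields $\Xi\lesssim\Xi(\tau)\lesssim A\tau^2\Lambda$. Thus
\begin{equation}\label{eq:after}
|\eta|+t|\dot\eta|\lesssim\Lambda(\tau/t)^2\quad\text{for }\tau\le t\le A^{-1/16}.
\end{equation}
From \eqref{eq:wm}, \eqref{eq:before} and \eqref{eq:after} we get $|m_1|\lesssim A\Lambda$, $|m_2|\lesssim A^{1/2}\Lambda$ and $|\dot\eta|\lesssim A^{1/4}\Lambda$. Since $m=\cE m+O(|\dot\eta|)$,
\[
\Sigma=\sum_{i,j\le2}n_{ij}\,B\cE e_i\otimes\cE e_j+O(A^{5/4}\Lambda^2),\qquad n_{ij}=m_im_j+A(\delta_{i1}\Theta_j+\delta_{j1}\Theta_i).
\]
Here $n_{22}\lesssim A\Lambda^2$. Because $\Theta_1=-\frac A2(\eta^2-1)$, we have $n_{11}=A^2$. Integration by parts gives $n_{12}=-Am_2(0)-A\int_0^t\eta\dot m_2\,ds$, so that by \eqref{eq:m2}
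\[
n_{12}(t)=-A^2\int_{t_0}^{\max\{t,t_0\}}\bigl(2M_{13}(0)+o(1)\bigr)\frac{\eta^2}Y\,ds+O(A\Lambda^2).
\]
By \eqref{eq:before} and \eqref{eq:after} the integral is $\lesssim\Lambda^2/(A\tau^2)\approx A^{-1/2}\Lambda^2$, with a matching lower bound when $t\ge\tau$. Finally $\cE e_i$ and $B\cE e_i$ equal $e_i+O(t)$ for $i\le2$.
\end{proof}

\section{Perturbation step}\label{s:blob}

An \emph{external field} is a continuous field $H$ on $B_{\kappa d}\times[0,T]$ which is divergence- and curl-free, satisfies $\|H(t)\|_{C^2}\le\sup_t\|\bar u(t)\|_{C^2}+1$, and has $M(t)=\nabla H(0,t)\in\cM$. Being harmonic, the rescaled field $\ell^{-1}(H(\ell x,t)-H(0,t))$ equals $Mx+O(\ell)$ on any fixed complex ball. We cut off a vector potential of its nonlinear part outside a large fixed ball, using a function of Gevrey class $2$. This gives a field $\tilde H$ as in Section \ref{ss:metric}.

The flow $\Phi$ of $\tilde H$ is holomorphic on the complex ball of radius $5$, where it does not feel the cut-off, and $\nabla\Phi=F+O(\ell)$ there. By the standard estimates for ordinary differential equations in Gevrey classes, $\cG-G$ is supported in a fixed ball and is $O(\ell)$ in a fixed Gevrey-$2$ norm. For two external fields put
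\[
E(t)=\sup_{s\le t}\|\delta H(s)\|_{C^1(B_{\kappa d})},\qquad\sigma=\Lambda^{-1}+\sup_{t\le\tau}\frac{E(t)}{W(t)^2},\qquad\alpha=\sigma\Lambda^{1/3}.
\]
Then $|\delta M|\le E$, and $\delta(\cG-G)=O(\ell E/d)$ in the same Gevrey norm. Recall that $\ell/d\ll h^2$. If $E(\tau)\le h$, Lemmas \ref{l:growth} and \ref{l:in} give $|\fc|\le A^C\sigma$.

Fix a non-zero Gevrey-$2$ function $b_0$ supported in the unit ball, and set
\[
b(y)=b_0(y_1,y_2,y_3/h),\qquad a=\Lambda^{-2/3},\qquad K(t)=\sigma aW(t)=\alpha\frac{W(t)}\Lambda,\qquad\Upsilon=\tfrac12a^2\fc^2\int b^2dy .
\]
For a holomorphic field $\phi$, we write $\|\phi\|$ for its supremum on the complex ball of radius $5$.

\begin{proposition}\label{p:blob}
To each external field $H$ one can assign a divergence-free datum $m_{\rm in}[H]\in C_c^\infty(B_2)$, depending continuously on $H\in C([0,T];C^1)$, with the following properties. Let $H'$ be an external field with $E(\tau)\le h$ and $\alpha\le h^{10}$; the choice $H'=H$ is allowed. Let $m$ and $m'$ solve \eqref{eq:metric} for $\cG$ and $\cG'$, both with datum $m_{\rm in}[H]$.
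\begin{enumerate}
\item[(i)] The solution $m'$ exists on $[0,T]$ and is smooth in space. Moreover $\|w'\|_{W^{1,\infty}}\lesssim A$, $\|w'\|_{L^2}\lesssim1$ and $\supp\curl m'\subset B_3$.
\item[(ii)] For a divergence-free holomorphic field $\phi$ put $Q(t,\phi)=-\int_0^t\!\int\delta(\curl m\times w)\cdot\phi$. If $t\le1/A$, then $|Q|\le A^CE\|\phi\|$. For every $t\le T$ and every constant matrix $P$,
\[
\Bigl|Q-\Upsilon\!\int_0^t\!\tr(\Sigma'P)\,ds\Bigr|\le A^C\Bigl[(E+\Lambda^{-1})\|\phi\|+hK^2\bigl(h^{1/5}|P|+\ell\|\phi\|+\|\nabla\phi-P\|\bigr)\Bigr].
\]
\end{enumerate}
\end{proposition}

\begin{proof}\hfill

\subsection*{Step 1 - Norms}
Let $J=\lceil A^2\rceil$, $R=10J^2$ and $\lambda=h^{-5/4}$. We use functions of $y\in\R^3$ and of an angle $\psi$, and denote the mean in $\psi$ by $\langle\cdot\rangle$. With $Z=(\partial_1,\partial_2,h\partial_3,\partial_\psi)$ and $r\le R$ define
\[
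\|f\|_r=\sum_{|\iota|\le r}\frac{R^{-2|\iota|}}{\iota!}\sum_{|\iota'|\le3}\|Z^{\iota+\iota'}f\|_{L^2(h^{-1}dy\,d\psi)} ,
\]
and define $|f|_r$ in the same way with $L^\infty$ norms. By the Leibniz rule and the Sobolev embedding, uniformly in $r$,
\[
\|f\|_{L^\infty}\lesssim\|f\|_r,\quad\|fg\|_r\lesssim\|f\|_r\|g\|_r,\quad\|fg\|_r\lesssim|f|_r\|g\|_r,\quad\|Zf\|_{r-1}\le A^C\|f\|_r .
\]
Fixed compactly supported Gevrey-$2$ functions of $(y_1,y_2,y_3/h)$ have bounded norm, and $|\cG-G|_R\lesssim\ell$. The operator $\Pi_G$ is a bounded Fourier multiplier. A Neumann series gives $\Pi_\cG=\Pi_G+O(\ell)$ in each norm $\|\cdot\|_r$.

We write $f=\cO(x)$ if $\|f\|_r\le A^Cx$, and we suppress the index $r$. Each map iterated below lowers $r$ by at most $3J$. We perform three iterations of at most $J+1$ steps, and the remaining operations cost $O(J)$, so $R$ is large enough. Quantities bounded by $h^{J/6}$ are called \emph{negligible}.

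Two estimates express the thinness of the layer. First, let $w=w(y)$ be divergence-free. Then $h\partial_3w_3=-h(\partial_1w_1+\partial_2w_2)$. The inequality $\sup|f|^2\le2\|f\|_{L^2}\|\partial f\|_{L^2}$ in the variable $y_3/h$, and the Sobolev embedding in $(y_1,y_2)$, give $|w_3|_{r-4}\le A^Ch^{1/2}\|w\|_r$. Hence
\begin{equation}\label{eq:hardy}
w\cdot\nabla f=\cO(h^{-1/2}\|w\|\,\|f\|).
\end{equation}
Second, for any field $f=f(y)$,
\begin{equation}\label{eq:thin}
\Pi_\cG(h\partial_3f)=\cE(h\partial_3f)+\cO(h\|f\|).
\end{equation}
Indeed, $(\cE-\Id)h\partial_3f$ has the form $e_3h\partial_3f_*$, which is the gradient of $hf_*$ up to $\cO(h\|f\|)$. Moreover $B\cE h\partial_3f-he_3\dv(B\cE f)$ is divergence-free.

\subsection*{Step 2 - The layer and the wave}
Take Gevrey-$2$ functions $f_0(z)$ and $\chi(y_1,y_2)$ as follows. The first is odd, supported in $[-2,2]$, and equal to $z$ on $[-1,1]$. The second is supported in the disc of radius $3/2$ and equals $1$ on the unit disc. Set
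\[
U=Ahf_0(y_3/h)\chi,\qquad m^0=U\cE e_1,\qquad w^0=UV,\qquad\bar m_0=Ue_1-e_3\int_{-\infty}^{y_3}\partial_1U .
\]
The field $\bar m_0$ is divergence-free and supported in $B_2$. By \eqref{eq:thin}, $\Pi_\cG\bar m_0=m^0+\cO(h^2)$. On $\supp b$ the pair $(m^0,w^0)$ is exactly the shear flow of Section \ref{s:ode}.

A \emph{profile} is a field $k(y,\psi,t)$ with $\langle k\rangle=0$, supported in $\{y\in\supp b\}$. It will be evaluated at $\psi=\lambda\xi\cdot y$, so $\nabla$ acts on it as $\nabla_\lambda=\nabla+\lambda\xi\partial_\psi$. Write $\nabla_\lambda=\Xi\,\lambda\partial_\psi$, where $\Xi=\xi+\lambda^{-1}\nabla\partial_\psi^{-1}=\xi+\cO(h^{1/4})$. Then $\Xi\cdot\cB\,\Xi=(\xi\cdot B\xi)(1-\mathcal S)$ with $\mathcal S=\cO(h^{1/4})$. Define
\[
\cQ k=\cB\Bigl(k-\Xi\sum_{j<J}\mathcal S^j(\xi\cdot B\xi)^{-1}\,\Xi\cdot\cB k\Bigr),\qquad\tilde w=\cQ k,\qquad\tilde m=\cG\tilde w .
\]
The operator $\cQ$ preserves supports in $y$, and $\cQ-\cQ_0=\cO(h^{1/4})$. The difference $\tilde m-k$ is a $\nabla_\lambda$-gradient, and $\nabla_\lambda\cdot\tilde w$ is negligible.

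Our unknowns are a profile $k$ and a field $\fm(y,t)$. Put $\bar m=\Pi_\cG(\bar m_0+\fm)$ and $\bar w=\cB\bar m$. Insert $\bar m+k$ into \eqref{eq:metric} and separate the mean from the oscillating part. Use \eqref{eq:id}, the identity $(\nabla_\lambda\times k)\times\bar w=\bar w\cdot\nabla_\lambda k+\nabla\bar w^Tk-\nabla_\lambda(\bar w\cdot k)$, and the relation $\dot\xi\cdot y+w^0\cdot\xi=0$ on $\supp b$. Up to gradients and negligible terms we obtain
\begin{equation}\label{eq:prof}
\partial_t\fm+\cN(\fm,k)=0,\qquad\partial_tk+\cL k+\cR(\fm,k)=0,
\end{equation}
where
\begin{align*}
\cN&=\bar w\cdot\nabla\bar m+\dv\langle\tilde w\otimes\tilde m\rangle+\tfrac12\nabla\cB(\bar m,\bar m)+\tfrac12\langle\nabla\cB(\tilde m,\tilde m)\rangle,\\
\cR&=\lambda\bigl((\bar w-w^0)\cdot\xi\bigr)\partial_\psi k+\bar w\cdot\nabla k+\nabla(\bar w-w^0)^Tk+\curl(\bar m-m^0)\times\tilde w\\
&\qquad+Ae_2\times(\cQ-\cQ_0)k+(\nabla_\lambda\times k)\times\tilde w-\langle(\nabla_\lambda\times k)\times\tilde w\rangle .
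\end{align*}

Suppose that $\fm=\cO(h^{3/2})$ and $k=\cO(h^{10})$. Then $\bar m=\cO(h)$, while $\bar m-m^0$ and $\bar w-w^0$ are $\cO(h^{3/2})$. By \eqref{eq:hardy}, $\cN=\cO(h^{3/2})$. Since $w^0_3=0$ and $\lambda h^{3/2}=h^{1/4}$, each term of $\cR$ is $\cO(h^{1/4}\|k\|)$.

Now compare two such pairs, with metrics $\cG$ and $\cG'$. The coefficients $B$, $\xi$, $V$, $\cE$ change by at most $A^CE$, and $\cB-B$ changes by at most $h^2E$. So $\delta\bar w$ is divergence-free and is $\cO(\|\delta\fm\|+hE)$, and $\delta(\bar w-w^0)=\cO(\|\delta\fm\|+h^{3/2}E)$. The same bounds hold for $\delta\bar m$ and $\delta(\bar m-m^0)$. Also $\delta(\cQ-\cQ_0)=\cO(h^{1/4}E)$. Writing $k^*=\|k\|+\|k'\|$, we get term by term
\begin{equation}\label{eq:lip}
\begin{split}
\delta\cN&=\cO\bigl(h^{1/2}\|\delta\fm\|+h^{-1}k^*\|\delta k\|+h^{3/2}E\bigr),\\
\delta\cR&=\cO\bigl(h^{1/4}\|\delta k\|+\lambda k^*\|\delta\fm\|+h^{1/4}Ek^*\bigr).
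\end{split}
\end{equation}
The terms with $E$ are absent if the metrics coincide.

\subsection*{Step 3 - The tuned solution}
For the field $H$ we solve for the mean forward in time and for the wave backward. Consider
\[
\cT(\fm,k)=\Bigl(-\int_0^t\cN\,ds,\ \ a\,k_-(t)\,b\cos\psi+\int_t^T\cU(t,s)\cR\,ds\Bigr)
\]
with the norms $\sup_t(h^{-3/2}\|\fm\|_r+a^{-1}W\|k\|_r)$. By Lemma \ref{l:growth} and \eqref{eq:lip}, $\cT0$ has norm at most $A^C$. On the ball of twice that radius, $\cT$ has Lipschitz constant at most $A^Ch^{1/4}\le h^{1/5}$. By Lemma \ref{l:iter} the iterate $(\fm,k)=\cT^{J+1}0$ solves \eqref{eq:prof} up to a negligible error, and
\begin{equation}\label{eq:base}
\fm=\cO(h^{3/2}),\qquad k=a\,k_-b\cos\psi+\cO(h^{1/5}a/W).
\end{equation}

At $t=0$ the metric is Euclidean. The field $\bar m_0+\tilde m(y,\lambda y_2,0)$ is compactly supported in $B_2$ and has negligible divergence. We remove this divergence with the Bogovskii operator of $B_2$ and call the result $m_{\rm in}[H]$. It is obtained by finitely many continuous operations, so it depends continuously on $H$.

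\subsection*{Step 4 - The same datum in the field $H'$}
We look for $(\fm',k')=(\fm+\delta\fm,k+\delta k)$ with $\delta\fm$ and $\delta k$ vanishing at $t=0$. Consider
\[
\cT'(\delta\fm,\delta k)=\Bigl(-\int_0^t\delta\cN\,ds,\ \ -\int_0^t\cU'(t,s)\bigl(\delta\cL\,k+\delta\cR\bigr)ds\Bigr),
\]
where $\delta\cN=\cN'(\fm',k')-\cN(\fm,k)$, and likewise for $\delta\cR$. Put $\cV=\min\{1,\sigma W^2\}$. Then $E\lesssim\cV$ on $[0,T]$: for $t\le\tau$ this follows from the definition of $\sigma$, and afterwards $\cV=1$. We use the norms
\[
\sup_t\bigl(h^{-3/2}\cV^{-1}\|\delta\fm\|_r+K^{-1}\|\delta k\|_r\bigr).
\]
The weights $\cV$ and $K$ are non-decreasing. By Lemmas \ref{l:growth} and \ref{l:in}, Duhamel's formula turns a source $\cO(K)$ into a solution $\cO(K)$.

On a ball of radius $A^C$ we have $k^*\le A^C(a/W+K)$. Since $a,\alpha\le h^{10}$ and $\sigma\le1$,
\[
\cV\,(a/W+K)\le2K,\qquad(a/W+K)\,K\le2h^{20}\cV .
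\]
With \eqref{eq:lip} these inequalities show that $\cT'0$ has norm at most $A^C$, and that $\cT'$ has Lipschitz constant at most $h^{1/5}$. After $J+1$ iterations, $(\fm',k')$ solves \eqref{eq:prof} for $\cG'$ up to a negligible error, and $\fm'=\cO(h^{3/2})$. By \eqref{eq:base}, \eqref{eq:lip} and Lemma \ref{l:iter},
\[
\delta k=-a\,b\cos\psi\int_0^t\cU'(t,s)\,\delta\cL\,k_-\,ds+\cO(h^{1/5}K).
\]
The integral equals $k_-(t)-\cU'(t,0)k_-(0)$. So Lemma \ref{l:in} gives
\begin{equation}\label{eq:shape}
k'=a\fc\,k_+'\,b\cos\psi+\cO(h^{1/5}K+a/W).
\end{equation}

\subsection*{Step 5 - Exact solutions}
Let $m_{\rm app}'=\Pi_{\cG'}(\bar m'+k'|_{\psi=\lambda\xi'\cdot y})$. Up to errors $O(h^{J/7})$ in $H^4$, it equals $\bar m'+\tilde m'|_{\psi=\lambda\xi'\cdot y}$, has datum $m_{\rm in}[H]$, and solves \eqref{eq:metric}. Its velocity is $O(Ah)$ in $L^\infty$, $O(1)$ in $L^2$, $O(A)$ in $W^{1,\infty}$, and $O(h^{-C})$ in $H^4$. As long as $\|w'-w'_{\rm app}\|_{W^{1,\infty}}\le1$, Lemma \ref{l:stab} and the energy estimates give
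\[
\|m'-m'_{\rm app}\|_{L^2}\le e^{CA}h^{J/7}\le h^{J/8},\qquad\|m'\|_{H^4}\le e^{CA}h^{-C}.
\]
By interpolation $\|w'-w'_{\rm app}\|_{W^{1,\infty}}\le h$, so these bounds hold on $[0,T]$. In particular $w'=o(1)$, and the vorticity stays in $B_3$. This proves (i). The same argument applies to $m$.

\subsection*{Step 6 - The far field}
Only the values of $\phi$ on $B_3$ enter $Q$. We may therefore replace $\phi$ by a divergence-free field on $\R^3$ which agrees with it on $B_4$, is affine far away, and satisfies $|\nabla\phi-P|\lesssim\|\nabla\phi-P\|$ everywhere. By \eqref{eq:id},
\[
Q=\int_0^t\!\!\int\delta\Bigl[\tr\bigl((w\otimes m)\nabla\phi\bigr)-\tfrac12\phi\cdot\nabla\cB(m,m)\Bigr]dy\,ds .
\]
Taking $P=0$, the first claim of (ii) follows from Lemma \ref{l:stab}.

For the second claim we replace the exact solutions by the approximate ones, at a cost smaller than $\Lambda^{-1}\|\phi\|$. The terms with zero mean in $\psi$ are supported in $\supp b$, where $\phi$ is analytic. They are negligible after $J$ integrations by parts in $y_2$. Thus $w\otimes m$ may be replaced by $\bar w\otimes\bar m+\langle\tilde w\otimes\tilde m\rangle$, and similarly for $m\otimes m$. By \eqref{eq:base} and \eqref{eq:shape},
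\begin{equation}\label{eq:stress}
\delta\langle\tilde w\otimes\tilde m\rangle=\tfrac12a^2\fc^2b^2\,w_+'\otimes m_+'+\cO(h^{1/5}K^2+a^2).
\end{equation}
Note that $h^{-1}a^2\le\Lambda^{-1}$. By \eqref{eq:prof} and \eqref{eq:lip}, $\delta\fm(t)=\cO(h^{1/2}\sup_{[0,t]}\|\delta\fm\|+h^{-1}K^2+E+\Lambda^{-1})$. Iterating this inequality $J$ times gives $\delta\fm=\cO(h^{-1}K^2+E+\Lambda^{-1})$. We insert this bound and \eqref{eq:stress} into the equation for $\delta\fm$. The leading term comes from $\partial_3$ acting on \eqref{eq:stress}. With \eqref{eq:thin} we find
\begin{equation}\label{eq:mean}
\delta\bar m=-\tfrac12a^2\fc^2\,\partial_3(b^2)\,\cE'\Theta'+\cO(h^{-4/5}K^2+E+\Lambda^{-1}).
\end{equation}
Now $\bar m=U\cE e_1+\cO(h^{3/2})$, $\int U\partial_3(b^2)\,dy=-A\int b^2dy$, and $\int|fg|\,dy\lesssim h\|f\|\|g\|$. Combining \eqref{eq:Sigma}, \eqref{eq:stress} and \eqref{eq:mean},
\[
\int\delta\bigl(\bar w\otimes\bar m+\langle\tilde w\otimes\tilde m\rangle\bigr)dy=\Upsilon\Sigma'+O\bigl(A^C(h^{6/5}K^2+E+\Lambda^{-1})\bigr).
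\]
The integrand has $L^1$ norm at most $A^C(hK^2+E+\Lambda^{-1})$, and so has its analogue for $m\otimes m$. This controls the terms containing $\nabla\phi-P$ and $\nabla\cB=O(\ell)$, and (ii) follows. (The contribution of $(E+\Lambda^{-1})|P|$ is avoided by first taking $P=\nabla\phi(0)$; changing $P$ then costs at most $A^ChK^2\|\nabla\phi-P\|$.)
\end{proof}

\section{From prepared flows to arrays}\label{s:array}

Fix $N\ge1$, and let $\nu=(e_2+e_3)/\sqrt2$. Put $x_0(t)=\bar x(t)$ and $x_n(0)=x_{n-1}(0)+d_{n-1}\nu$. To external fields $H_1,\dots,H_N$, where $H_n$ has the parameters of index $n$, we associate the centres $x_n(t)=x_n(0)+\int_0^tH_n(0,s)\,ds$. Let $L=1+2\sup|\bar M|$. Let $\mathcal H$ be the set of $N$-tuples such that, for all $n$ and $t$,
\begin{equation}\label{eq:class}
\|H_n-\bar u(\bar x+\cdot)\|_{C^2}\le d_0^{1/2},\qquad|x_n-x_{n-1}-d_{n-1}\bar F\nu|\le\kappa d_{n-1}e^{L(t-T)} .
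\end{equation}
This set is convex, and closed in $\prod_nC([0,T];C^1(\bar B_{\kappa d_n}))$. It contains the tuple obtained by following $\bar u$ along its own trajectories. For small $\kappa$ and $i\ne j$ we have $|x_i-x_j|\approx d_{\min\{i,j\}}$ and $|x_i-x_j|\ge10\kappa d_{\min\{i,j\}}$.

Let $(H_n)\in\mathcal H$. Suppose that, for each $n$, a solution $m_n$ of \eqref{eq:metric} in the field $H_n$ is given, with divergence-free datum in $C_c^\infty(B_2)$ and with the bounds of Proposition \ref{p:blob}(i). The $n$-th \emph{blob} is the vorticity $\omega_n$ defined by
\[
\omega_n\bigl(x_n(t)+\ell_n\Phi_n(y,t),t\bigr)=\nabla\Phi_n\curl m_n(y,t).
\]
It is $O(A_n)$, it is supported in $B(x_n,C\ell_n)$, and it solves the vorticity equation with velocity $H_n(\cdot-x_n)+\cK\omega_n$.

Next we define the outer flow. Choose $r_*>0$ so that $\curl\bar u$, and the image of $\supp\curl\varpi$ under the flow of $\bar u$, stay outside $B(\bar x(t),3r_*)$. Let $\chi(\cdot,t)$ be a cut-off equal to $1$ on $B(\bar x(t),r_*)$ and supported in $B(\bar x(t),2r_*)$. The field $f=\curl[(1-\chi)(-\Delta)^{-1}\sum\omega_n]$ is $O(\ell_1^2)$ in every $C^k$. For $0\le\theta\le\ell_1^2$, let $u_o$ be the divergence-free field with constant mean and datum $\bar u(0)+\theta\varpi$ whose curl solves the vorticity equation with velocity $u_o+f$. By the usual stability estimates, $u_o$ exists on $[0,T]$ and $u_o-\bar u=O(\ell_1^2)$ in $C^1_tC^k_x$. Its vorticity stays outside $B(\bar x,2r_*)$, hence in the region where $f=\sum\cK_{\mathbb T}\omega_n$. Finally put
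\begin{equation}\label{eq:star}
H_n^*=\Bigl[u_o+\sum_{j\ne n}\cK_{\mathbb T}\omega_j+(\cK_{\mathbb T}-\cK)\omega_n\Bigr](x_n+\cdot).
\end{equation}
If $H_n^*=H_n$ for all $n$, then $v=u_o+\sum\cK_{\mathbb T}\omega_n$ has constant mean and its curl solves the vorticity equation. So $v$ is a smooth solution of the Euler equations. We call such a solution an \emph{array}.

\begin{lemma}\label{l:inv}
The tuple $(H_n^*)$ belongs to $\mathcal H$, with strict inequalities in \eqref{eq:class} and in the definition of $\cM$. The field $H_n^*$ is harmonic on $B_{2\kappa d_n}$, where it is bounded and Lipschitz in time, uniformly over $\mathcal H$.
\end{lemma}

\begin{proof}
The contribution of $\omega_j$ to \eqref{eq:star} is its integral against a kernel which is analytic at scale $d_j$ or larger. This contribution, its spatial derivatives up to order three, and, by the vorticity equation, its time derivative and that of its gradient, are $O(A_j\ell_j^3d_j^{-C})\le\ell_j^2$. Moreover $|x_n-\bar x|\lesssim d_0$ and $|\dot x_n-\dot{\bar x}|\le d_0^{1/2}$. Thus $H_n^*-\bar u(\bar x+\cdot)=O(d_0)$ in $C^2$, and $\nabla H_n^*(0,\cdot)-\bar M=O(d_0^{1/2})$ in $W^{1,\infty}$.

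At $t=0$ the blob velocities are compactly supported with zero mean, so they do not contribute to \eqref{eq:star}. Hence $\nabla H_n^*(0,0)=\bar M(0)+\theta\nabla\varpi$, whose $12$-entry vanishes.

It remains to check the centres $x_n^*$, where $x_0^*=\bar x$. The blobs $j\le n-2$ generate a field with gradient $o(1)$ between $x_{n-1}$ and $x_n$. The other blobs generate velocities $o(d_{n-1})$ at these two points. Therefore $\dot x_n^*-\dot x_{n-1}^*=\bar M(x_n-x_{n-1})+o(d_{n-1})$. Integration gives the second inequality of \eqref{eq:class}, with $\kappa$ replaced by $(\frac12+o(1))\kappa$.
\end{proof}

Take $\theta=0$ and, for each $n$, the solution $m_n$ with datum $m_{\rm in}[H_n]$. By Proposition \ref{p:blob} and Lemmas \ref{l:stab} and \ref{l:inv}, the map $(H_n)\mapsto(H_n^*)$ is a continuous and compact map of $\mathcal H$ into itself. Schauder's theorem gives a fixed point. We call the resulting array $v=v_{N,0}$ the \emph{reference array}, and we let $u_N$ be its datum.

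Every array satisfies (i) and (ii) of Theorem \ref{thm:main} uniformly in $N$, once $A_0$ is large. Indeed, $\cK_{\mathbb T}\omega_n$ is $O(A_n\ell_n)$ in $L^\infty$, $O(A_n)$ in $W^{1,\infty}$, and $O_q(A_n\ell_n^{3/q})$ in $W^{1,q}$. The last bounds have sum $o(1)$. If $\ell_{n+1}\le r<\ell_n$, increments over distance $r$ are bounded by a constant times
\[
\sum_{j\le n+1}A_jr+\sum_{j\ge n+2}A_j\ell_j\lesssim A_{n+1}r\le r|\log r|^{125},
\]
because $|\log\ell_n|=A_{n+1}^{1/125}$.

\section{From arrays to non-uniqueness}\label{s:chain}

\begin{proof}[Proof of Proposition \ref{p:chain}]\hfill

\subsection*{Step 1 - Controlled perturbations}
Let $H_n$, $W_n$ and $\Lambda_n$ belong to the reference array. We call $\theta\in[0,\ell_1^2]$ \emph{controlled} if the solution $v'$ with datum $u_N+\theta\varpi$ is an array on $[0,T]$, with fields $(H_n')\in\mathcal H$, and if for all $n\le N$
\begin{equation}\label{eq:control}
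E_n(\tau_n)\le h_n,\qquad\alpha_n\le\exp(-A_n^{1/25}).
\end{equation}
Here $E_n$, $\sigma_n$, $\alpha_n$, $K_n$, $\fc_n$ and $\Upsilon_n$ are the quantities of Section \ref{s:blob} for the pair $(H_n,H_n')$. The blobs of $v'$ have the data $m_{\rm in}[H_n]$, and \eqref{eq:control} ensures that Proposition \ref{p:blob} applies to each of them. Since $\delta H_N(\cdot,0)=\theta\varpi(x_N(0)+\cdot)$, a controlled $\theta$ satisfies
\begin{equation}\label{eq:theta}
\theta\le\sigma_N\le\Lambda_N^{-1/3}\ll\ell_N^2 .
\end{equation}
In Steps 2 and 3 we fix a controlled $\theta$.

\subsection*{Step 2 - Interaction of the blobs}
Put $\delta\omega_j=\omega_j'(x_j'+\cdot)-\omega_j(x_j+\cdot)$. Let $\Psi$ be a holomorphic field on a complex ball of radius $C\ell_j$, with $C$ large, and let $[\Psi]_i$ be the supremum of $|\nabla^i\Psi|$ there. We drop the index $j$ for a moment. A change of variables and the vorticity equation give
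\[
\int\delta\omega\cdot\Psi\,dx=\ell^3Q(t,\phi)+O\bigl(\ell^3AE([\Psi]_0+[\Psi]_1)\bigr),\qquad\phi=\ell\,\nabla\Phi^{-1}(\curl\Psi)(\ell\Phi),
\]
where $\Phi$ is frozen at time $t$. Take $P=\ell^2F^{-1}\nabla\curl\Psi(0)F$. Then $\|\nabla\phi-P\|\lesssim\ell^2[\Psi]_1+\ell^3([\Psi]_2+[\Psi]_3)$, and Proposition \ref{p:blob} yields
\begin{equation}\label{eq:far}
\begin{split}
\int\delta\omega\cdot\Psi\,dx&=\ell^3\Upsilon\int_0^t\tr(\Sigma'P)\,ds+O\Bigl(\ell^2(E+\Lambda^{-1})\sum_{i\le3}[\Psi]_i\Bigr)\\
&\qquad+O\Bigl(A^C\ell^5hK^2\bigl([\Psi]_1+h^{1/5}[\Psi]_2+\ell[\Psi]_3\bigr)\Bigr).
\end{split}
\end{equation}
Let $S_j(t)$ be the supremum of the left-hand side over times up to $t$ and over $\Psi$ with $\sum_{i\le3}[\Psi]_i\le1$. We have three bounds:
\begin{equation}\label{eq:S}
S_j\lesssim\ell_j^2,\qquad S_j\lesssim\ell_j^2E_j\ \text{ if }t\le1/A_j,\qquad S_j\lesssim\ell_j^2(E_j+\Lambda_j^{-1})+A_j^C\ell_j^5h_jK_j^2 .
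\end{equation}

Now fix $n\le N$ and consider times $t\le\tau_n$. Since $|\delta x_j|\le tE_j$, the $L^2$ estimate for the outer equation gives
\[
X:=\sup_{[0,t]}\|\delta u_o-\theta\varpi\|_{L^2}\lesssim t\Bigl(\theta+\sum_j(S_j+\ell_j^2E_j)\Bigr).
\]
The field $\delta u_o-\theta\varpi$ is harmonic near $\bar x(t)$, so $X$ controls its $C^1$ norm there. The contribution of $\omega_j$ to $H_i$ is an integral against an analytic kernel which depends on $x_i-x_j$. By \eqref{eq:class} this vector stays in a convex set on which the kernel and its first few derivatives are $O(d_{\min\{i,j\}}^{-C_1})$, for a fixed $C_1$. Hence \eqref{eq:star} gives
\begin{equation}\label{eq:inter}
\|\delta H_i-\theta\varpi(x_i+\cdot)\|_{C^1}\lesssim X+tE_i+\sum_jd_{\min\{i,j\}}^{-C_1}\bigl(S_j+\ell_j^2(E_i+E_j)\bigr).
\end{equation}
Note that $\sum_j\ell_j^2d_j^{-2C_1}=o(1)$, and that $\tau_n\le1/A_j$ for $j<n$.

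First use the second bound of \eqref{eq:S} for $j<n$ and the first for $j\ge n$. Multiply \eqref{eq:inter} by $d_i^{C_1}$, take the maximum over $i\le n$, and absorb the small terms. With \eqref{eq:theta} we get
\begin{equation}\label{eq:improve}
E_n(\tau_n)\lesssim d_n^{-C_1}(\theta+\ell_n^2)\ll h_n .
\end{equation}

Next use the second bound for $j<n$, the third for $j=n,n+1$, and the first for $j\ge n+2$. Set
\[
\cP=\ell_{n+1}^5h_{n+1}\alpha_{n+1}^2\quad(\cP=0\text{ if }n=N),\qquad\cZ(t)=\Lambda_n^{-9/10}W_n(t)^2 .
\]
We have $K_n^2\le\Lambda_n^{-1}W_n^2$. By \eqref{eq:scales}, both $\Lambda_{n+1}^{-1}$ and $\ell_{n+2}$ are smaller than $\Lambda_n^{-1}$. The same absorption now gives
\begin{equation}\label{eq:upper}
\max_{i\le n+1}d_i^{C_1}E_i\lesssim\theta+A_{n+1}^C\cP+\Lambda_n^{-1}W_n^2 .
\end{equation}
Return to \eqref{eq:inter} with $i=n$, but keep the term produced by $\delta\omega_{n+1}$, namely $\mathcal D=(\cK_{\mathbb T}\delta\omega_{n+1})(x_n-x_{n+1}+\cdot)$; it is absent if $n=N$. Estimating all the other terms by \eqref{eq:upper}, we obtain
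\begin{equation}\label{eq:main}
\bigl\|\delta H_n-\theta\varpi(x_n+\cdot)-\mathcal D\bigr\|_{C^1}\le o(1)(\theta+E_n)+A_{n+1}^C\cP+C\cZ .
\end{equation}
If $n<N$, then $\theta\le\Lambda_n^{-1}$ by \eqref{eq:theta}, so the terms with $\theta$ can be included in $\cZ$.

\subsection*{Step 3 - Transmission of the signal}
We call the index $n$ \emph{active} if $\sigma_n\ge\Lambda_n^{-1/2}$, and \emph{polarized} if $|\fc_n|\ge\sigma_n/A_n$. We prove three claims.

\smallskip
\emph{(a) If $n<N$ is active, so is $n+1$.} By \eqref{eq:upper} and \eqref{eq:scales}, $\sigma_n\le\Lambda_n^{o(1)}(\alpha_{n+1}^2+\Lambda_n^{-1})$. Hence $\alpha_{n+1}^2\ge\Lambda_n^{-1}$, and $\sigma_{n+1}=\alpha_{n+1}\Lambda_{n+1}^{-1/3}\ge\Lambda_{n+1}^{-1/2}$.

\smallskip
\emph{(b) If $N$ is active, it is polarized.} By \eqref{eq:main}, $E_N\lesssim\theta+\cZ$ and $(\delta M_N)_{13}=(1+o(1))\theta+O(\cZ)$ on $[0,\tau_N]$. Thus $\sigma_N\lesssim\theta+\Lambda_N^{-9/10}$, which forces $\sigma_N\lesssim\theta$. By Lemma \ref{l:growth} the weight $\eta_-\eta_-'$ is $O(W^{-2})$, is $\approx1$ for $t\le A_N^{-1/2}$, and decays rapidly in $\sqrt{A_N}\,t$. So \eqref{eq:c} gives $\fc_N\ge c\theta-A_N^C\Lambda_N^{-9/10}\gtrsim\sigma_N$.

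\smallskip
\emph{(c) Suppose that $n+1\le N$ is polarized, and put $I=\ell_{n+1}^5d_n^{-5}\Upsilon_{n+1}A_{n+1}^{3/2}\Lambda_{n+1}^2$. Then}
\begin{equation}\label{eq:trans}
I\gtrsim\frac{\cP}{A_{n+1}d_n^5},\qquad\sigma_n\lesssim IA_n^{-1/2}+\Lambda_n^{-9/10},\qquad|\fc_n|\ge cIA_n^{-1/2}-\Lambda_n^{-4/5}.
\end{equation}
\emph{In particular, if $n$ is active, it is polarized.}

The first inequality follows from the definitions of $\Upsilon$ and $\alpha$, since $\int b^2\approx h$. To prove the others, we apply \eqref{eq:far} with $j=n+1$ to the kernels representing $\mathcal D$ and $\nabla\mathcal D$. They satisfy $[\Psi]_i\lesssim d_n^{-3-i}$. So the last error in \eqref{eq:far} is at most $A_{n+1}^C(d_n+h_{n+1}^{1/5}+\ell_{n+1}/d_n)I\ll\tau_{n+1}I$. By \eqref{eq:upper} the other error is $O(\cP+\cZ)$. The term $A_{n+1}^C\cP$ in \eqref{eq:main} is also much smaller than $\tau_{n+1}I$. Since $\tau_n\le A_{n+1}^{-1/16}$, Lemma \ref{l:out} describes the main term. It gives first
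\[
E_n(t)\lesssim I(t+\tau_{n+1})+\cZ(t)\qquad\text{for }t\le\tau_n .
\]

Let $\Gamma(x)=1/(4\pi|x|)$. The kernel representing $\partial_3\mathcal D_1(0)$ satisfies $\nabla\curl\Psi(0)=-\nabla^2\partial_1\partial_3\Gamma(x_n-x_{n+1})+O(1)$. Its contraction with $e_1\otimes e_2+e_2\otimes e_1$ is $-2\partial_1^2\partial_2\partial_3\Gamma(x_n-x_{n+1})+O(1)$. On the plane $x_1=0$,
\[
\partial_1^2\partial_2\partial_3|x|^{-1}=-15\,x_2x_3|x|^{-7},
\]
which does not vanish at $-\nu$. Since $x_n-x_{n+1}=-d_n(\nu+O(\kappa+t))$, the contraction has size $d_n^{-5}$ and a fixed sign when $\kappa$ is small. Also $F=\Id+O(t)$. Lemma \ref{l:out} and \eqref{eq:main} therefore give, with a sign independent of $t\le\tau_n$,
\[
\pm(\delta M_n)_{13}(t)\ge cIt-CI\tau_{n+1}-C\cZ(t).
\]
Now $\tau_{n+1}=\kappa/A_n$, and $t/W_n^2\lesssim A_n^{-1/2}$ by Lemma \ref{l:growth}. This proves the bound on $\sigma_n$. In \eqref{eq:c}, the term $cIt$ contributes $\gtrsim IA_n^{-1/2}$. The term $I\tau_{n+1}$ and the error term contribute $O(I/A_n)$, apart from multiples of $\cZ$. Those contribute at most $A_n^C\Lambda_n^{-9/10}$. This proves \eqref{eq:trans}.

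\subsection*{Step 4 - Conclusion}
The value $\theta=0$ is controlled, with $\alpha_n=\Lambda_n^{-2/3}$. Controlled solutions have a uniform Lipschitz bound for fixed $N$, hence uniform bounds in every Sobolev space. So the set of controlled $\theta$ is closed. Let $[0,\theta_N]$ be its component containing $0$. By \eqref{eq:theta}, $\theta_N\to0$.

We claim that at $\theta_N$ equality holds in the second condition of \eqref{eq:control} for some $n$. All the other inequalities are strict, by Lemma \ref{l:inv}, \eqref{eq:theta} and \eqref{eq:improve}. For $\theta$ near $\theta_N$ the solution $v'$ is smooth on $[0,T]$, and its vorticity splits into the transported pieces $\omega_n'$ and an outer part. Define $x_n'$ as the trajectory of $v'-\cK\omega_n'$, and put $H_n'=(v'-\cK\omega_n')(x_n'+\cdot)$. These objects depend continuously on $\theta$, and they exhibit $v'$ as an array as long as the inequalities persist. If the claim failed, $[0,\theta_N]$ could therefore be enlarged. In particular $\theta_N>0$.

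Take $\theta=\theta_N$, and let $n$ satisfy $\alpha_n=\exp(-A_n^{1/25})$. Then $n$ is active. By (a) all the indices $n,\dots,N$ are active. By (b) and (c) they are all polarized. Suppose that $n\ge2$, and apply (c) to the pair $n-1,n$. Since $\alpha_n=\exp(-A_{n-1}^{4/25})$ and $4/25<1/6$, the relations \eqref{eq:scales} give $I\ge\Lambda_{n-1}^{-o(1)}$. By \eqref{eq:trans} and the bound $|\fc|\le A^C\sigma$ we get $\sigma_{n-1}\ge\Lambda_{n-1}^{-o(1)}$. So $\alpha_{n-1}>1$, which contradicts \eqref{eq:control}. Hence $n=1$, and
\[
E_1(T)\ge\sigma_1-\Lambda_1^{-1}\ge\exp(-CA_1^{1/6}).
\]
The right-hand side does not depend on $N$.

It remains to pass to the $L^2$ norm. Let $\chi$ equal $1$ on $B(x_1,3\kappa d_1)$ and be supported in $B(x_1,4\kappa d_1)$. While $|\delta x_1|\le\kappa d_1$, we have $\omega_1=\chi\curl v$ and $\omega_1'=\chi\curl v'$. So $\delta(v-\cK\omega_1)=\delta v-\cK(\chi\curl\delta v)$. This field is harmonic on $B(x_1,3\kappa d_1)$, and its $L^2$ norm there is at most $C(A_0)\|\delta v\|_{L^2}$. Interior estimates and Gr\"onwall's inequality for $\delta x_1$ give $E_1(T)\le C(A_0)\sup_t\|\delta v\|_{L^2}$, provided the right-hand side is small. Therefore $\sup_t\|\delta v\|_{L^2}\ge c(A_0)>0$. The uniform bounds for the solutions $v_{N,\theta}$, $0\le\theta\le\theta_N$, were obtained at the end of Section \ref{s:array}.
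\end{proof}

\end{document}
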